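\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\nn}{\mathbf n}
\newcommand{\Vis}{\operatorname{Vis}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Visibility problem for restricted families of directions}
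\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M\subset S^{d-1}$ be a connected analytic manifold of dimension $m\geq1$ that spans $\R^d$. We prove that every compact $K\subset\R^d$ satisfies $\dimH\Vis_e(K)\leq d-1/(d-m+1)$ for almost every $e\in M$, and that this is sharp for all $d$ and $m$. The case $m=d-1$ recovers the theorems of Orponen and Rutar and of He, Jian and Liang. For each non-degenerate curve of directions the optimal bound is $d-1/d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$ be compact and let $e$ be a nonzero vector. The points of $K$ that can be seen from the direction $e$ form the \emph{visible part}
\begin{equation}
\Vis_e(K)=\big\{x\in K: K\cap(x+[0,\infty)e)=\{x\}\big\}.
\end{equation}
The visibility problem asks how large its Hausdorff dimension can be for typical $e$.

The first results, for special planar sets, are due to J\"arvenp\"a\"a, J\"arvenp\"a\"a, MacManus and O'Neil \cite{JJMO} and to O'Neil \cite{ONeil}. The expected bound was $d-1$; see \cite[Problem~11]{Mattila2004}. For arbitrary compact sets, Orponen \cite{Orponen2023} proved the almost sure bound $d-1/(50d)$, and D\k{a}browski \cite{Dabrowski} reached $d-1/6$. Estimates for Ahlfors regular sets can be found in \cite{Dabrowski,LiTaylor}.

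In 2026, Orponen and Rutar \cite{OR} proved the bound $3/2$ in the plane. It is attained in every direction by an example from \cite{Orponen2026,OR}. He, Jian and Liang \cite{HJL} then deduced the sharp bound $d-1/2$ in $\R^d$ by slicing with planes.

These theorems discard a null set of $S^{d-1}$. When $d\geq3$, they therefore say nothing about an observer who moves along a curve. The analogous question for Marstrand's theorem is the restricted projection problem of F\"assler and Orponen \cite{FO}, where a non-degenerate curve turns out to be as good as the whole sphere; see \cite{GGW,JeonOh}. For visible parts of general compact sets we know of no earlier bound below $d$ along a curve in $S^{d-1}$, $d\geq 3$.

In this paper we find the optimal bound for manifolds of directions of each dimension. In contrast with the projection problem, the answer depends on that dimension.

\begin{theorem}\label{thm:main}
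Let $1\leq m\leq d-1$, and let $M\subset S^{d-1}$ be a connected $m$-dimensional real-analytic submanifold that spans $\R^d$. Then every compact $K\subset\R^d$ satisfies
\begin{equation}\label{eq:main}
\dimH\Vis_e(K)\leq d-\frac1{d-m+1}\quad\text{for $\HH^m$-almost every $e\in M$.}
\end{equation}
For each pair $(d,m)$ there are $M$ and $K$ for which equality holds almost everywhere.
\end{theorem}

Taking $M=S^{d-1}$ gives the upper bounds of \cite{OR,HJL}, which our proof does not assume. The spanning hypothesis is necessary, since a compact set of dimension $d$ can meet each translate of a hyperplane in at most one point. When $1<m<d-1$, a particular $M$ may admit a better bound, and we do not determine it.

Theorem~\ref{thm:main} is a consequence of the following result, which is sharp for each individual curve. We call $\gamma\colon[0,1]\to\R^d$ \emph{non-degenerate} if it is $C^d$ and $\det(\gamma,\gamma',\dots,\gamma^{(d-1)})$ never vanishes.

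\begin{theorem}\label{thm:curve}
Let $d\geq2$ and let $\gamma$ be non-degenerate. Then every compact $K\subset\R^d$ satisfies
\begin{equation}\label{eq:curve}
\dimH\Vis_{\gamma(t)}(K)\leq d-\frac1d\quad\text{for almost every $t\in[0,1]$.}
\end{equation}
Moreover, there is a compact $K$ with $\dimH\Vis_{\gamma(t)}(K)\geq d-1/d$ for every $t\in[0,1]$.
\end{theorem}

For instance, the optimal bound along a small circle of $S^2$ is $8/3$. We pass from Theorem~\ref{thm:curve} to Theorem~\ref{thm:main} by the slicing method of \cite{HJL}, together with a local form of Bertini's theorem.

Theorem~\ref{thm:curve} rests on two propositions. As in \cite{Orponen2023,Dabrowski}, the upper bound comes from showing that many unblocked rays force a large high-frequency term. However, $L^2$ smoothing along $\gamma$ is only of order $1/(2d-2)$, which is less than $1/d$ for $d\geq3$. We use instead a velocity averaging estimate, in the sense of \cite{GLPS}, which becomes stronger where the average is small.

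\begin{proposition}\label{prop:key}
Let $\gamma$ be non-degenerate, let $\widehat\psi\in C_c^\infty(\R^d\setminus\{0\})$, and put $w(x)=(1+|x|)^{-d-1}$. Suppose that $h\colon[0,1]\times\R^d\to[0,1]$ and $\sigma(t,x)=\gamma(t)\cdot\nabla_xh(t,x)$ are integrable, and let $G=\int_0^1h(t,\cdot)\,dt$. Then, for all $\eps>0$ and $R\geq1$,
\begin{equation}\label{eq:key}
\int_{\R^d}\frac{|\psi*G|^{2d-2}}{(w*G)^{d-2}}\leq C_{\gamma,\psi,\eps}\,R^\eps\big(\|\sigma\|_1+R^{-1}\|h\|_1\big).
\end{equation}
\end{proposition}

The proof combines decoupling with an induction on the order of degeneracy, a scheme developed in \cite{PS,BGHS,KLO}. The denominator plays the role of the multiplicity in refined decoupling \cite{GIOW}. The new difficulty is that this weight must stay isotropic, although the induction rescales anisotropically.

The second proposition provides the examples.

\begin{proposition}\label{prop:example}
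Let $d\geq3$ and $\gamma(t)=(1,t,\gamma_2(t),\dots,\gamma_{d-1}(t))$. Suppose that there is a continuous map $\nn\colon[0,1]\to\R^d$, with last coordinate $1$, such that
\begin{equation}\label{eq:contact}
|\nn(t')\cdot\gamma(t)|\leq C|t-t'|^{d-1}\qquad(t,t'\in[0,1]).
\end{equation}
Then for each $\eps>0$ there is a compact $K\subset\R^d$ with $\dimH\Vis_{\gamma(t)}(K)\geq d-1/d-\eps$ for all $t\in[0,1]$.
\end{proposition}

This is a digit construction based on Behrend's convexity argument \cite{Behrend}. It is related to the point--line configurations of \cite{LZ,HPVZ,Pohoata}, and especially to Pohoata's use of a positive definite form.

Propositions~\ref{prop:key} and~\ref{prop:example} are proved in Sections~2 and~3, and the two theorems in Section~4.

\section{Proof of Proposition 1.3}

We first fix notation and state the decoupling theorem. Coordinates in $\R^d$ are numbered $0,\dots,d-1$. We write $h_t=h(t,\cdot)$, and $a(D)$ is the Fourier multiplier with symbol $a$. For an invertible matrix $A$ put $f_A(x)=|\det A|^{-1}f(A^{-1}x)$; a positive number stands for that multiple of the identity.

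Fix a strictly positive Schwartz function $\phi$ with compactly supported Fourier transform. For $N\geq1$ let $w^{(N)}(x)=(1+|x|)^{-d-N}$. Then
\begin{equation}\label{eq:weights}
w^{(N)}\approx\sum_{k\geq0}2^{-Nk}\phi_{2^k}\approx\sum_{k\geq0}2^{-Nk}w^{(N+1)}_{2^k}.
\end{equation}

The following theorem is due to Bourgain, Demeter and Guth. See \cite{GLYZ} for the formulation with boxes.

\begin{lemma}[\cite{BDG}]\label{lem:BDG}
Let $\Gamma(\tau)=(\tau^n/n!,\dots,\tau^2/2,\tau)\in\R^n$ and $2\leq p\leq n(n+1)$. Let $J$ range over disjoint subintervals of $[-1,1]$ of length $1/L$, and suppose that $\widehat{f_J}$ is supported in
$$
\Big\{\Gamma(\tau)+\sum_{i=1}^nc_i\Gamma^{(i)}(\tau):\ \tau\in\overline J,\ |c_i|\leq CL^{-i}\Big\}.
$$
Then $\|\sum_Jf_J\|_p\lesssim_{n,C,\eps}L^\eps(\sum_J\|f_J\|_p^2)^{1/2}$ for every $\eps>0$.
\end{lemma}

We only need $p=2n$. By Fubini's theorem and Minkowski's inequality, the lemma also holds on $\R^d$ when the support condition is imposed on the first $n$ frequency coordinates.

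Put $\Phi_0(u,U)=|u|$, and $\Phi_n(u,U)=|u|^{2n}U^{1-n}$ for $n\geq1$, with $\Phi_n(0,0)=0$. For $n\geq1$ and $\eta>0$ we have
\begin{align}
\Phi_n(u,U)&\lesssim\Phi_{n-1}(u,U)\quad\text{if }|u|\lesssim U\lesssim1,\label{eq:Phi1}\\
(|u|-\eta U)_+^{n+1}&\leq\eta^{1-n}\Phi_n(u,U).\label{eq:Phi2}
\end{align}
By a \emph{symbol} we mean a function $a(t,\xi)$, measurable in $t$ and smooth in $\xi$, each of whose $\xi$-derivatives is bounded uniformly in $t$.

Proposition~\ref{prop:key} is the case $n=d-1$, $N=1$, $a=\widehat\psi$ of the next statement, which is suited to induction.

\begin{proposition}\label{prop:ind}
Let $0\leq n\leq d-1$, $B,N\geq1$ and $\eps>0$. Let $I$ be an interval of length at most $1$, and let $\gamma\colon I\to\R^d$ be a $C^d$ curve with
$$
|\gamma^{(j)}|\leq B\quad(0\leq j\leq d),\qquad|\gamma\wedge\gamma'\wedge\dots\wedge\gamma^{(n)}|\geq1/B.
$$
Let $a$ be a symbol supported where $|\xi|\leq B$ and $\sum_{j\leq n}|\xi\cdot\gamma^{(j)}(t)|\geq1/B$. Suppose that $h\colon I\times\R^d\to[0,1]$ and $\sigma=\gamma\cdot\nabla_xh$ are integrable, and put
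$$
g=\int_Ia(t,D)h_t\,dt,\qquad W=\int_Ih_t*w^{(N)}\,dt.
$$
Then, for all $R\geq1$,
$$
\int\Phi_n(g,W)\leq CR^\eps\big(\|\sigma\|_1+R^{-1}\|h\|_1\big),
$$
where $C$ depends only on $d,B,N,\eps$ and the bounds for the derivatives of $a$.
\end{proposition}

\begin{proof}
If $n=0$, then $a(t,D)h_t=b(t,D)\sigma_t$ with $b=a/(2\pi i\,\xi\cdot\gamma(t))$. Hence $\|g\|_1\lesssim\|\sigma\|_1$.

Let $n\geq1$, and assume the statement for $n-1$ and all values of the other parameters. For an interval $\theta\subset I$ put
$$
\calE(\theta)=R^\eps\big(\|\sigma\|_{L^1(\theta\times\R^d)}+R^{-1}\|h\|_{L^1(\theta\times\R^d)}\big).
$$
This is additive in $\theta$. Let $L$ be a large power of $2$, to be chosen independently of $R$ and $h$, and let $H=L^n$. Dependence of constants on $L$ is always indicated. For $\zeta\in\R^d$ write $\zeta'=(\zeta_0,\dots,\zeta_{n-1})$. Fix $\chi\in C_c^\infty(\R^n)$ equal to $1$ on the ball of radius $nB^2$ about the origin.

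\medskip
\noindent\emph{Step 1: rescaling the induction hypothesis.}
Let $F_t$ be a matrix, measurable in $t$, whose columns are $\gamma(t),\dots,\gamma^{(n)}(t)$ followed by an orthonormal basis of their orthogonal complement. For $0<\rho\leq1$ put
$$
T_\rho=\operatorname{diag}(\rho^{-n},\dots,\rho^{-1},1,\dots,1),\qquad A_{t,\rho}=F_tT_\rho.
$$
Thus $\|A_{t,\rho}^{-1}\|\lesssim1$, and $(A_{t,\rho}^{\mathsf T}\xi)_j=\rho^{j-n}\xi\cdot\gamma^{(j)}(t)$ for $j\leq n$. If $|t-t_0|\leq\rho$ and $j<n$, Taylor's formula gives
$$
\rho^{j-n}\gamma^{(j)}(t)=\sum_{i=j}^{n-1}O(1)\,\rho^{i-n}\gamma^{(i)}(t_0)+O(1).
$$
The other columns of $A_{t,\rho}$ are bounded. By symmetry in $t$ and $t_0$, it follows that
\begin{equation}\label{eq:frames}
\|A_{t_0,\rho}^{-1}A_{t,\rho}\|+\|A_{t,\rho}^{-1}A_{t_0,\rho}\|\lesssim1\qquad(|t-t_0|\leq\rho).
\end{equation}

Let $|\theta|\leq\rho$, $s\geq1$ and $N'\geq1$. Let $b(t,\zeta)$ be a symbol supported in a fixed compact subset of $\{\zeta'\neq0\}$, and put
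$$
u=\int_\theta b(t,sA_{t,\rho}^{\mathsf T}D)h_t\,dt,\qquad U=\int_\theta h_t*w^{(N')}_{sA_{t,\rho}}\,dt.
$$
We claim that
\begin{equation}\label{eq:rescaled}
\int\Phi_n(u,U)\leq Cs\,\calE(\theta),
\end{equation}
where $C$ depends on $b$ only through its support and derivative bounds.

Fix $t_0\in\theta$ and $A=sA_{t_0,\rho}$. With $t=t_0+\rho\tau$, define
$$
\tilde h_\tau(x)=h_t(Ax),\qquad\tilde\gamma(\tau)=\rho^{-n}A_{t_0,\rho}^{-1}\gamma(t).
$$
Then $\tilde\gamma(\tau)\cdot\nabla\tilde h_\tau(x)=s\rho^{-n}\sigma_t(Ax)$. The vectors $\tilde\gamma,\dots,\tilde\gamma^{(n)}$ are the first columns of $A_{t_0,\rho}^{-1}A_{t,\rho}$, and the higher derivatives are bounded. By \eqref{eq:frames}, the curve $\tilde\gamma$ and the symbol $b(t,(A_{t_0,\rho}^{-1}A_{t,\rho})^{\mathsf T}\xi)$ satisfy the hypotheses of order $n-1$, with uniform constants.

The associated functions $\tilde g,\tilde W$ obey $u(Ax)=\rho\tilde g(x)$, $U(Ax)\approx\rho\tilde W(x)$ and $|\tilde g|\lesssim\tilde W\lesssim1$. By \eqref{eq:Phi1} and the induction hypothesis,
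$$
\int\Phi_n(u,U)\lesssim\rho^{n+1}R^\eps\big(s\rho^{-n-1}\|\sigma\|_{L^1(\theta\times\R^d)}+R^{-1}\rho^{-1}\|h\|_{L^1(\theta\times\R^d)}\big).
$$
This proves \eqref{eq:rescaled}.

\medskip
\noindent\emph{Step 2: comparing weights of different shapes.}
Define
$$
V_{\theta,\rho}=\int_\theta h_t*w^{(N)}_{HA_{t,\rho}}\,dt.
$$
We claim that, for $|\theta|\leq\rho$, there is a function $Z\geq0$ such that
\begin{equation}\label{eq:compare}
V_{\theta,\rho/L}\leq C_0V_{\theta,\rho}+Z,\qquad\int Z^{n+1}\lesssim_L\calE(\theta),
\end{equation}
with $C_0$ independent of $L$.

For integers $k,l\geq0$ let
$$
G_{k,l}=\int_\theta h_t*\phi_{2^kHA_{t,2^{-l}\rho}}\,dt,\qquad v_l=\sum_{k\geq0}2^{-Nk}G_{k,l},
$$
and define $U_{k,l}$ like $G_{k,l}$, with $w^{(N+1)}$ in place of $\phi$. By \eqref{eq:weights},
\begin{equation}\label{eq:vl}
v_l\approx V_{\theta,2^{-l}\rho}\approx\sum_{k\geq0}2^{-Nk}U_{k,l},\qquad v_l\lesssim1.
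\end{equation}

Let $f=\phi_{T_{1/2}}-\phi$, so that $\widehat f$ vanishes on $\{\zeta'=0\}$. For a large $\Lambda=2^{l_0}$, split $f=f_1+f_2$ by
$$
\widehat{f_2}(\zeta)=\widehat f(\zeta)\,\chi((T_{1/\Lambda}\zeta)').
$$
Then $\widehat{f_1}\in C_c^\infty(\{\zeta'\neq0\})$. The function $\widehat f(T_{1/\Lambda}^{-1}\zeta)\chi(\zeta')$ is supported in a fixed compact set, and it and all its derivatives are $O(1/\Lambda)$. Therefore $|f_2|\lesssim\Lambda^{-1}w^{(N+1)}_{T_{1/\Lambda}}$.

Define $u_{k,l}$ like $G_{k,l}$, with $f_1$ in place of $\phi$, and let $z_{k,l}=(|u_{k,l}|-\Lambda^{-1}U_{k,l})_+$. We obtain
\begin{equation}\label{eq:diff}
|G_{k,l+1}-G_{k,l}|\leq z_{k,l}+C\Lambda^{-1}(U_{k,l}+U_{k,l+l_0}).
\end{equation}
Cut $\theta$ into $2^l$ intervals of length at most $2^{-l}\rho$. Then $z_{k,l}$ is at most the sum of the corresponding functions for these intervals. H\"older's inequality, \eqref{eq:Phi2} and \eqref{eq:rescaled} give
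$$
\int z_{k,l}^{n+1}\lesssim_{\Lambda,L}2^{nl}2^k\calE(\theta).
$$
Fix $\kappa\in(\frac n{n+1},1)$ and put $z=\sum_{k,l}2^{-Nk-\kappa l}z_{k,l}$. By the triangle inequality in $L^{n+1}$, we have $\int z^{n+1}\lesssim_{\Lambda,L}\calE(\theta)$.

The sum $S=\sum_l2^{-\kappa l}|v_{l+1}-v_l|$ is finite. By \eqref{eq:vl} and \eqref{eq:diff},
$$
S\leq z+C\Lambda^{\kappa-1}\sum_l2^{-\kappa l}v_l\leq z+C'\Lambda^{\kappa-1}(v_0+S).
$$
Choose $\Lambda$ so that $C'\Lambda^{\kappa-1}\leq1/(2L)$. Then $S\leq2z+v_0/L$, and so
$$
v_{\log_2L}\leq v_0+LS\leq2v_0+2Lz.
$$
Together with \eqref{eq:vl}, this proves \eqref{eq:compare}.

\medskip
\noindent\emph{Step 3: localization.}
Cut $I$ into short intervals and use a smooth partition of unity in $\xi$. This splits $a$ into $O_L(1)$ pieces, each supported in the product of an interval and a ball on which every $\xi\cdot\gamma^{(j)}(t)$, $j\leq n$, varies by at most $L^{-n}$. Shrinking $I$ decreases $W$, so it suffices to treat one piece.

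If $\sum_{j<n}|\xi\cdot\gamma^{(j)}(t)|\geq1/(2B)$ somewhere on this piece, then the sum is at least $1/(4B)$ on all of it. In that case \eqref{eq:Phi1} and the induction hypothesis finish the proof. So we may assume that $I\subset[0,1)$, that $a(t,\cdot)$ is supported in a ball $\Omega$, and that
\begin{equation}\label{eq:local}
|\xi\cdot\gamma^{(n)}(t)-\lambda|\leq L^{-n}\qquad(t\in I,\ \xi\in\Omega)
\end{equation}
for some number $\lambda$ with $|\lambda|\approx1$.

An \emph{arc of scale} $\rho=L^{-i}$ is the intersection of $I$ with an $L$-adic interval of length $\rho$. For such an arc $\theta$ put
$$
g_\theta=\int_\theta a(t,D)\chi((A_{t,\rho}^{\mathsf T}D)')h_t\,dt,\qquad J(\theta)=\int\Phi_n(g_\theta,V_{\theta,\rho}).
$$
At scale $1$ we have $g_I=g$ and $V_{I,1}\approx_LW$. It remains to bound $J(I)$.

\medskip
\noindent\emph{Step 4: the recursion.}
Let $\theta$ have scale $\rho$, and let $\theta'$ run over its subarcs of scale $\rho/L$. We claim that
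\begin{equation}\label{eq:recursion}
J(\theta)\leq CL^\eps\sum_{\theta'}J(\theta')+C_L\calE(\theta),
\end{equation}
with $C$ independent of $L$.

In the variable $\zeta=A_{t,\rho}^{\mathsf T}\xi$, the multipliers defining $g_\theta$ and $g_{\theta'}$ are symbols with bounded support, with bounds independent of $\rho$. Hence
\begin{equation}\label{eq:pointwise}
|g_\theta|\lesssim_LV_{\theta,\rho},\qquad|g_{\theta'}|\lesssim_LV_{\theta',\rho}.
\end{equation}
The two multipliers agree when $|\zeta'|\leq L^{-n}$. Thus \eqref{eq:rescaled}, with $s=H$, yields
\begin{equation}\label{eq:error}
\int\Phi_n\Big(g_\theta-\sum_{\theta'}g_{\theta'},V_{\theta,\rho}\Big)\lesssim_L\calE(\theta).
\end{equation}

Next we show that
\begin{equation}\label{eq:weighteddec}
\int\Phi_n\Big(\sum_{\theta'}g_{\theta'},V_{\theta,\rho}\Big)\lesssim L^\eps\sum_{\theta'}\int\Phi_n(g_{\theta'},V_{\theta',\rho}).
\end{equation}
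Fix $t_0\in\theta$ and compose all functions with $A_{t_0,\rho}$, so that the frequency variable becomes $\zeta=A_{t_0,\rho}^{\mathsf T}\xi$. Suppose that the multiplier of $g_{\theta'}$ is nonzero at $(t,\xi)$, where $t\in\theta'$. Then $c_i=\rho^{i-n}\xi\cdot\gamma^{(i)}(t)$ is $O(L^{i-n})$ for $i<n$. Put $\tau=(t_0-t)/\rho$. Taylor's formula at $t$ and \eqref{eq:local} give
$$
\zeta'=\lambda\Gamma(\tau)+\sum_{i=0}^{n-1}c_i\Gamma^{(n-i)}(\tau)+O(L^{-n}).
$$
The vectors $\Gamma'(\tau),\dots,\Gamma^{(n)}(\tau)$ are bounded and have determinant $\pm1$, so the last error can be absorbed in the $c_i$. Up to the dilation by $\lambda$, this is the support condition of Lemma~\ref{lem:BDG}.

Tile $\R^d$ by cubes $Q$ of side $H$ with centres $x_Q$, and let $\varphi_Q(x)=\phi((x-x_Q)/H)$. Multiplication by $\varphi_Q$ enlarges Fourier supports by $O(L^{-n})$ only. Since $V_{\theta,\rho}=\sum_{\theta'}V_{\theta',\rho}$, Lemma~\ref{lem:BDG} and H\"older's inequality give
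$$
\int_Q\Big|\sum_{\theta'}g_{\theta'}\Big|^{2n}\lesssim L^\eps\Big(\sum_{\theta'}\|g_{\theta'}\varphi_Q\|_{2n}^2\Big)^n\leq L^\eps\,V_{\theta,\rho}(x_Q)^{n-1}\sum_{\theta'}\frac{\|g_{\theta'}\varphi_Q\|_{2n}^{2n}}{V_{\theta',\rho}(x_Q)^{n-1}}.
$$
By \eqref{eq:frames}, each of the weights $V=V_{\theta,\rho},V_{\theta',\rho}$ satisfies $V(x)\lesssim(1+|x-y|/H)^{d+N}V(y)$ in the present coordinates. Divide by $V_{\theta,\rho}(x_Q)^{n-1}$ and sum over $Q$. The rapid decay of $\phi$ gives \eqref{eq:weighteddec}.

Finally, apply \eqref{eq:compare} to $\theta'$. Where $V_{\theta',\rho/L}\leq2C_0V_{\theta',\rho}$, we have
$$
\Phi_n(g_{\theta'},V_{\theta',\rho})\lesssim\Phi_n(g_{\theta'},V_{\theta',\rho/L}).
$$
At all other points $C_0V_{\theta',\rho}\leq Z$, and \eqref{eq:pointwise} gives $\Phi_n(g_{\theta'},V_{\theta',\rho})\lesssim_LZ^{n+1}$. Therefore
$$
\int\Phi_n(g_{\theta'},V_{\theta',\rho})\leq CJ(\theta')+C_L\calE(\theta').
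$$
Combined with \eqref{eq:error} and \eqref{eq:weighteddec}, this proves \eqref{eq:recursion}.

\medskip
\noindent\emph{Step 5: iteration.}
Fix $L$ so large that $C\leq L^\eps$ in \eqref{eq:recursion}, and let $i_0\geq0$ be the least integer with $L^{i_0}\geq R$. If $\theta$ has scale $\rho=L^{-i_0}$, then \eqref{eq:pointwise} and $V_{\theta,\rho}\lesssim\rho$ give
$$
J(\theta)\lesssim_L\int V_{\theta,\rho}^{n+1}\lesssim\rho^n\|h\|_{L^1(\theta\times\R^d)}\leq\calE(\theta).
$$
Iterating \eqref{eq:recursion}, we find $J(I)\lesssim_L(i_0+1)L^{2\eps i_0}\calE(I)\lesssim_LR^{3\eps}\calE(I)$. Since $\eps$ is arbitrary, the induction is closed.
\end{proof}

\section{Proof of Proposition 1.4}

The construction has two parts. We first attach a sequence of labels to each point of the plane equipped with a slope. If one point lies on the line of another, agreement of their labels forces both the points and the slopes to be close. Roughly speaking, one digit of label determines one digit of each. We then store the labels in the last coordinate of $\R^d$, where \eqref{eq:contact} allows us to use only one digit in $d$.

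Let $N=2\ell+3$ be a large odd integer, and let $\lambda$ be an integer that is large in terms of $N$. Call an integer $p$ \emph{paired} if $p=Na+i$ with $a\in\Z$ and $|i|\leq\ell$. In that case put
$$
\tau(p)=2a+i,\qquad p^*=N(a+i)-i=N\tau(p)-p.
$$
The map $p\mapsto p^*$ is an involution of the paired integers that preserves $\tau$. The other integers form two residue classes modulo $N$ and are called \emph{spare}. For spare $q$ put
$$
\tau(q)=\lfloor2q/N\rfloor-\ell-1.
$$
Each value of $\tau$ is taken by at most $\ell+1$ paired integers and at most two spare ones. Also $p=N\tau(p)/2+O(N^2)$ for all $p$, and $\tau(p)\geq s_0:=-\ell-1$ for $p\geq1$.

\begin{lemma}\label{lem:positions}
Let $p$ be paired, let $q\in\Z$, and suppose that $\tau(p),\tau(q)\geq s$. Unless $\tau(p)=s$ and $q=p^*$, we have
$$
p+q\leq Ns-3\qquad\text{or}\qquad p+q\geq Ns+\max\{1,\tau(p)+\tau(q)-2s\}.
$$
\end{lemma}

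\begin{proof}
Write $p=Na+i$, and suppose first that $q=Nb+j$ is paired. If $a+b<s$, then $p+q\leq Ns-N+2\ell=Ns-3$. Otherwise both terms on the right of
$$
p+q-Ns=(N-2)(a+b-s)+(\tau(p)+\tau(q)-2s)
$$
are nonnegative. If both vanish, then $\tau(p)=s$ and $q=Ns-p=p^*$.

If $q$ is spare, add the inequalities $p\geq N(\tau(p)-\ell)/2$ and $q\geq N(\tau(q)+\ell+1)/2$.
\end{proof}

A \emph{datum} consists of a number $z\in[0,1]$ and two digit expansions
$$
t=\sum_pt_p\lambda^{-p},\qquad y=\sum_py_p\lambda^{-p},\qquad t_p,y_p\in\{0,\dots,\lambda-1\},
$$
in which the digits with $p\leq0$ are zero. We require every $y_p$ to be a multiple of $N^3$, and $y_p=0$ for spare $p$. The slope $t\in[0,1]$ is unrestricted. For $s\geq s_0$ put
$$
t^{[s]}=\sum_{\tau(p)<s}t_p\lambda^{-p},\qquad y^{[s]}=\sum_{\tau(p)<s}y_p\lambda^{-p},
$$
let $P_s$ be the set of paired $p$ with $\tau(p)=s$, and define
$$
u_s=\lambda^{Ns}\Big(z-t^{[s]}y-(t^{[s+1]}-t^{[s]})(y-y^{[s+1]})\Big)-\frac12\sum_{p\in P_s}t_p^2.
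$$
An \emph{$s$-label} of the datum is a list consisting of
\begin{itemize}
\item the digits $t_q$, for spare $q$ with $\tau(q)=s$;
\item the differences $t_{p^*}-y_p$, for $p\in P_s$;
\item a residue $k_s$ modulo $\lambda^3$ with $\dist(u_s-k_s,\lambda^3\Z)\leq1$.
\end{itemize}
Every datum has an $s$-label. There are at most $A=(2\lambda)^{\ell+6}$ possible $s$-labels, and we identify them with distinct elements of $\{0,\dots,A-1\}$.

\begin{lemma}\label{lem:labels}
Let $(t,y,z)$ and $(t',y',z')$ be data with $z'-z=t(y'-y)$. Suppose that they have a common $s$-label, and that $t_p=t'_p$ and $y_p=y'_p$ whenever $\tau(p)<s$. Then the same equalities hold when $\tau(p)=s$.
\end{lemma}

\begin{proof}
Let $\Delta$ denote a primed quantity minus the unprimed one. For $p\in P_s$ put $\delta_p=\Delta y_p$, and let $H=\max_{p\in P_s}|\delta_p|$. The common label gives $\Delta t_{p^*}=\delta_p$, and $\Delta t_q=0$ for spare $q$ with $\tau(q)=s$. So we must show that $H=0$.

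Write $t=t^{[s]}+\alpha+\hat t$ and $y=y^{[s]}+\beta+\hat y$. Here $\alpha,\beta$ collect the digits with $\tau=s$, and $\hat t,\hat y$ those with $\tau>s$. Since $\Delta z=t\Delta y$,
\begin{equation}\label{eq:three}
\Delta\big(z-t^{[s]}y-\alpha\hat y\big)=(\alpha+\hat t)\,\Delta\beta-(\Delta\alpha)\,\hat y'+\hat t\,\Delta\hat y.
\end{equation}
Multiply by $\lambda^{Ns}$ and expand the three products in digits. Each term has the form $c\lambda^{Ns-p-q}$, where $c\in\Z$, $p$ is a paired position of $y$, $q$ is a position of $t$, and $\tau(p),\tau(q)\geq s$.

The terms with $p\in P_s$ and $q=p^*$ add up to $\sum_{p\in P_s}t_{p^*}\delta_p$. The terms with $p+q\leq Ns-3$ are multiples of $\lambda^3$. For the others, put $E=\tau(p)+\tau(q)-2s$ and use Lemma~\ref{lem:positions}. In the first two products of \eqref{eq:three} we have $|c|\leq\lambda H$, so the term is at most $H\lambda^{1-\max\{1,E\}}$ in absolute value. In the third we have $|c|\leq\lambda^2$ and $E\geq2$, so it is at most $\lambda^{2-E}$. At most $(E+1)N^2$ pairs $(p,q)$ have a given $E$. Hence these terms add up to $O(N^2(1+H))$, with an absolute constant.

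On the other hand,
$$
\Delta\Big(\frac12\sum_{p\in P_s}t_p^2\Big)=\sum_{p\in P_s}t_{p^*}\delta_p+\frac12\sum_{p\in P_s}\delta_p^2.
$$
The common residue $k_s$ gives $\dist(\Delta u_s,\lambda^3\Z)\leq2$. Consequently,
$$
\dist\Big(\frac12\sum_{p\in P_s}\delta_p^2,\ \lambda^3\Z\Big)\lesssim N^2(1+H).
$$
Since $\sum\delta_p^2\leq N\lambda^2<\lambda^3$, the nearest multiple of $\lambda^3$ is $0$. Thus $H^2\lesssim N^2(1+H)$, so $H\lesssim N^2$. But $H$ is a multiple of $N^3$ and $N$ is large. Therefore $H=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Put $\rho_s=C_1\lambda^{-dNs/2}$, where $C_1$ is large in terms of $N$, $\lambda$ and the constant in \eqref{eq:contact}. Let $K$ be the set of points
$$
x=(y,z,x_2,\dots,x_{d-1})\in[0,1]^{d-1}\times[0,2\rho_{s_0}]
$$
for which there are a datum $(t,y,z)$ and $s$-labels $m_s$ of it such that
\begin{equation}\label{eq:store}
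\dist\Big(\frac{\nn(t^{[s]})\cdot x}{\rho_s}-\frac{m_s}A,\ \Z\Big)\leq\frac1{4A}\qquad\text{for all }s\geq s_0.
\end{equation}
These are closed conditions on $x$, the digits and the labels, which range over a compact product space. Hence $K$ is compact. Let $K_t\subset K$ be the set of points that arise from data of slope $t$.

We first show that $K_t\subset\Vis_{\gamma(t)}(K)$. Let $x\in K_t$, and let $x'\in K$ lie on $x+\R\gamma(t)$. Then $x'-x=(y'-y)\gamma(t)$, and in particular $z'-z=t(y'-y)$. Suppose that the two data have the same digits at all positions with $\tau<s$; this is automatic for $s=s_0$. Then $t^{[s]}$ is the same for both, and $|y'-y|$ and $|t-t^{[s]}|$ are $O_{N,\lambda}(\lambda^{-Ns/2})$. By \eqref{eq:contact} and the choice of $C_1$,
$$
|\nn(t^{[s]})\cdot(x'-x)|\leq C|y'-y|\,|t-t^{[s]}|^{d-1}<\frac{\rho_s}{2A}.
$$
Now \eqref{eq:store} forces $m_s=m'_s$, and Lemma~\ref{lem:labels} shows that the digits with $\tau=s$ agree. By induction $y'=y$, so $x'=x$.

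It remains to estimate $\dimH K_t$. Fix $t$, an admissible $y$, the coordinates $z,x_2,\dots,x_{d-2}$, and a choice of labels. For each $s$, condition \eqref{eq:store} asks that $x_{d-1}$ lie in a $\rho_s$-periodic union of intervals of length $\rho_s/(2A)$. Each such interval contains at least $\lambda^{dN/2}/(4A)$ intervals of the next generation. By the mass distribution principle, the admissible $x_{d-1}$ form a set of dimension at least
$$
1-\frac{2\log(4A)}{dN\log\lambda}.
$$
The admissible $y$ form a set of dimension at least $(1-2/N)\log(\lambda/N^3)/\log\lambda$. The dimension of a set is at least that of its base plus the infimum of the dimensions of its fibres \cite[2.10.25]{Federer}. Hence
$$
\dimH K_t\geq\Big(1-\frac2N\Big)\frac{\log(\lambda/N^3)}{\log\lambda}+(d-2)+1-\frac{2\log(4A)}{dN\log\lambda}.
$$
As $\lambda\to\infty$, the right side tends to $d-\frac2N-\frac{N+9}{dN}$. This exceeds $d-1/d-\eps$ when $N$ is large.
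\end{proof}

\section{Proofs of Theorems 1.1 and 1.2}

We treat curves first. A point $x\in K$ belongs to $\Vis_e(K)$ exactly when $K\cap(x+[1/j,j]e)=\emptyset$ for all $j\geq1$. Thus $\{(e,x):x\in\Vis_e(K)\}$ is a Borel set.

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
\emph{Step 1: reduction to counting cubes.}
For \eqref{eq:curve} we may pass to a short arc, change coordinates, and multiply $\gamma$ by a positive function. So assume that the first coordinate of $\gamma$ is $1$ and that $K\subset[0,1)^d$. Fix $0<\alpha<1/d$ and $s=d-\alpha$, and choose $\eps>0$ with $d\alpha+(d+1)\eps<1$.

Call a dyadic cube $Q$ of side $\delta$ \emph{$t$-rich} if $\HH^s_\infty(\Vis_{\gamma(t)}(K)\cap Q)\geq c_0\delta^s$, where $c_0=c_0(d)$ is small. Then $\HH^s$-almost every point of $\Vis_{\gamma(t)}(K)$ lies in arbitrarily small $t$-rich cubes. Indeed, consider the visible points that lie in no $t$-rich cube of side at most $2^{-j}$. Any cover of them by dyadic cubes of side at most $2^{-j}$ can be refined so as to halve the sum of the $s$-th powers of the sides. Hence they form an $\HH^s$-null set.

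Fix a small dyadic $\delta$, and let $\calQ$ be the family of $\delta$-cubes that are $t$-rich for some $t$. For $Q\in\calQ$, let $I_Q$ be the set of $t$ for which some probability measure $\nu$ on $\overline Q$ satisfies
\begin{equation}\label{eq:source}
\nu(B(x,r))\leq C(r/\delta)^s\quad\text{for all }x,r,\qquad K\cap\big(\spt\nu+[\delta,2]\gamma(t)\big)=\emptyset.
\end{equation}
The set $I_Q$ is open in $[0,1]$. If $C=C(d)$ is large enough, Frostman's lemma \cite[Theorem~8.8]{Mattila1995} shows that $t\in I_Q$ whenever $Q$ is $t$-rich. We shall prove that
\begin{equation}\label{eq:count}
\delta^d\sum_{Q\in\calQ}|I_Q|\lesssim\delta^\alpha.
\end{equation}
Given this, for each $s'>s$ and almost every $t$, the sum of $(\operatorname{diam}Q)^{s'}$ over the $t$-rich cubes of all small sizes is finite. Hence $\dimH\Vis_{\gamma(t)}(K)\leq s$ almost everywhere, and \eqref{eq:curve} follows as $\alpha\to1/d$.

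\medskip
\noindent\emph{Step 2: a measure carried by unblocked rays.}
Choose compact sets $I'_Q\subset I_Q$ with $|I'_Q|\geq|I_Q|/2$. A measure that satisfies \eqref{eq:source} for one $t$ does so for all nearby $t$. By compactness, there is a Borel choice $\nu_{Q,t}$, $t\in I'_Q$, with finitely many values, such that the sets $\spt\nu_{Q,t}+[\delta,2]\gamma(t)$ stay at a uniformly positive distance from $K$.

For each $t$, tile $\R^d$ by the tubes parallel to $\gamma(t)$ through the dyadic $\delta$-cubes of $\{x_0=0\}$. For each tube, consider the cubes $Q$ with $t\in I'_Q$ whose centres lie in it. If there are any, select one with the smallest first coordinate, breaking ties in a fixed order. Define measures $\mu_t$ and $\mu$ by
$$
\int f\,d\mu_t=\delta^{d-1}\sum_{Q\text{ selected}}\int_\delta^2\!\!\int f(x+u\gamma(t))\,d\nu_{Q,t}(x)\,du,\qquad\mu=\int_0^1\mu_t\,dt.
$$
Then $\dist(\spt\mu,K)>0$. There are $O(\delta^{1-d})$ selected cubes, so $\mu_t$ and $\gamma(t)\cdot\nabla\mu_t$ are measures of total variation $O(1)$.

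For $r\leq\delta$, a tube of radius $r$ has $\nu_{Q,t}$-measure $O((r/\delta)^{s-1})$. Since at most one cube is selected per tube, it follows that
\begin{equation}\label{eq:upperdensity}
\mu_t(B(x,r))\lesssim\max\{1,\delta/r\}^\alpha\,r^d\qquad(x\in\R^d,\ r>0).
\end{equation}
If $x\in Q\in\calQ$ and $t\in I'_Q$, then the rays from the cube selected in the tube of $Q$ pass within $O(\delta)$ of $x$. Thus $\mu_t(B(x,C\delta))\gtrsim\delta^d$. Writing $G_r=\mu*\phi_r$ and $W_r=\mu*w_r$, we get
\begin{equation}\label{eq:lowerdensity}
G_\delta(x)\gtrsim|I_Q|\qquad(x\in Q\in\calQ).
\end{equation}

Let $\Lambda$ be a large power of $2$, depending only on $d$ and $\eps$. The Fourier transform of $\phi-\phi_{1/2}$ vanishes at $0$. Cutting it off smoothly to $|\xi|\lesssim1/\Lambda$, as in Step~2 of Section~2, we obtain
\begin{equation}\label{eq:split}
\phi-\phi_{1/2}=\psi+O(\Lambda^{-1}w_\Lambda),\qquad\widehat\psi\in C_c^\infty(\R^d\setminus\{0\}).
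\end{equation}
For small $c>0$ we can write $\psi=\tilde\psi*\phi_c$, where $\tilde\psi$ has the same Fourier support. Also $w*\phi_c\approx w$. Apply Proposition~\ref{prop:key} with $\tilde\psi$ and $R=1/\min\{r,\delta\}$ to the functions $(\mu_t*\phi_{cr})(r\,\cdot)$, after dividing them by the bound $C\max\{1,\delta/r\}^\alpha$ supplied by \eqref{eq:upperdensity}. The left side of \eqref{eq:key} is homogeneous of degree $d$, so for all $r>0$
\begin{equation}\label{eq:applied}
\int\frac{|\psi_r*\mu|^{2d-2}}{W_r^{d-2}}\lesssim\max\{1,\delta/r\}^{\alpha(d-1)}\min\{r,\delta\}^{-\eps}\,r.
\end{equation}

\medskip
\noindent\emph{Step 3: a stopping scale.}
For a dyadic number $a\geq\delta^\alpha$, let $\calQ_a$ consist of the cubes with $a/2<|I_Q|\leq a$. Put
$$
\omega(r)=\max\{(r/\delta)^\eps,(r/\delta)^{3/4}\}.
$$
Let $x\in K\cap Q$ with $Q\in\calQ_a$. Since $x\notin\spt\mu$, the quotient $G_r(x)/\omega(r)$ tends to $0$ as $r\to0$. It also does so as $r\to\infty$. Let $r=r(x)$ maximize it over all dyadic $r$. By \eqref{eq:lowerdensity} and maximality,
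$$
G_r(x)\gtrsim a\,\omega(r),\qquad G_{r/2}(x)\leq2^{-\eps}G_r(x),\qquad G_{2^kr}(x)\leq2^{3k/4}G_r(x)\quad(k\geq0).
$$
The last inequality and \eqref{eq:weights} give $W_r(x)\approx G_r(x)$ and $W_{\Lambda r}(x)\lesssim\Lambda^{3/4}G_r(x)$. For $\Lambda$ large, \eqref{eq:split} then yields
$$
|\psi_r*\mu(x)|\geq(1-2^{-\eps}-C\Lambda^{-1/4})\,G_r(x)\gtrsim W_r(x).
$$
Moreover $|\nabla(\psi_r*\mu)|\lesssim W_r/r$, and $W_r\approx W_r(x)$ on $B(x,r)$. So the integrand in \eqref{eq:applied} is $\gtrsim(a\,\omega(r))^d$ on a ball of radius comparable to $r$ about $x$.

Let $Y_r$ be the set of these points $x$ with $r(x)=r$, and let $n_r$ be the least number of $r$-balls that cover it. By \eqref{eq:applied},
$$
n_rr^d\lesssim a^{-d}\delta^{1-\eps}\times
\begin{cases}
(r/\delta)^{1-(d-1)\alpha-(d+1)\eps},&r\leq\delta,\\
(r/\delta)^{1-3d/4},&r>\delta.
\end{cases}
$$
For each $Q\in\calQ_a$, either $Q$ meets some $Y_r$ with $r>\delta$, or $K\cap Q$ is covered by the sets $Y_r$ with $r\leq\delta$. Recall that $\HH^s_\infty(K\cap Q)\geq c_0\delta^s$, and that a ball of radius at most $\delta$ meets $O(1)$ cubes. Therefore
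$$
\delta^d\,\#\calQ_a\lesssim\sum_{r>\delta}n_rr^d+\sum_{r\leq\delta}(\delta/r)^\alpha n_rr^d\lesssim a^{-d}\delta^{1-\eps}.
$$
The two series converge because $d\geq2$ and $d\alpha+(d+1)\eps<1$. The cubes with $|I_Q|\leq\delta^\alpha$ contribute at most $\delta^\alpha$ to \eqref{eq:count}. The others contribute
$$
\lesssim\sum_{a\geq\delta^\alpha}a^{1-d}\delta^{1-\eps}\lesssim\delta^{1-\eps-(d-1)\alpha}\leq\delta^\alpha.
$$
This proves \eqref{eq:count}, and with it \eqref{eq:curve}.

\medskip
\noindent\emph{Step 4: sharpness.}
For $d=2$ we use the compact set of \cite{Orponen2026}, whose visible parts have dimension at least $3/2$ in every direction.

Let $d\geq3$ and fix $t_0$. Choose linear coordinates in which $\gamma(t_0),\dots,\gamma^{(d-1)}(t_0)$ is the standard basis. For $t$ near $t_0$, let $\nn(t)$ be the vector with last coordinate $1$ that is orthogonal to $\gamma(t),\dots,\gamma^{(d-2)}(t)$. Taylor's formula gives \eqref{eq:contact}. Divide $\gamma$ by its first coordinate and use the second coordinate as the parameter. A linear change of these two coordinates makes the parameter interval $[0,1]$. Hence Proposition~\ref{prop:example} applies to an arc around $t_0$.

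Finitely many such arcs cover the curve. Letting $\eps\to0$, we obtain compact sets $K_j\subset B(0,1)$, $j\geq1$, with $\sup_j\dimH\Vis_{\gamma(t)}(K_j)\geq d-1/d$ for every $t$. Choose a unit vector $v$ that is parallel to no $\gamma(t)$, and put
$$
K=\{0\}\cup\bigcup_{j\geq1}2^{-j}(v+cK_j).
$$
If $c$ is small, a line through two different pieces is nearly parallel to $v$. So the pieces do not block one another in the directions $\gamma(t)$, and $K$ is the required set.
\end{proof}

We now turn to manifolds. Let $M$ be as in Theorem~\ref{thm:main} with $m\geq2$, and put
$$
k=d-m+1,\qquad\calP_e=\{P\in G(d,k):e\in P\},\qquad\calF=\{(e,P):e\in M,\ P\in\calP_e\}.
$$
We give $\calP_e$ its invariant probability measure. Call $(e,P)\in\calF$ \emph{transversal} if $P+T_eM=\R^d$. Near such a pair, the projection $\calF\to G(d,k)$ is a submersion, and its fibres are the analytic curves $M\cap P$. Call a transversal pair \emph{good} if $M\cap P$ is a non-degenerate curve in $P$ near $e$.

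\begin{lemma}\label{lem:bertini}
Almost every pair in $\calF$ is good.
\end{lemma}

\begin{proof}
By analyticity, every germ of $M$ spans $\R^d$. Fix $e\in M$. We first find a linear hyperplane through $e$, transversal to $M$ at $e$, that is spanned by the germ at $e$ of its intersection with $M$.

Let $V$ be the space of linear forms that vanish at $e$, regarded as germs of functions on $M$. For $\ell\in V$ with $d_e\ell\neq0$, let $Z_\ell$ be the germ of $M\cap\ker\ell$, and put
$$
N_\ell=\{f\in V:\ f|_{Z_\ell}=0,\ d_ef=0\}.
$$
A form that vanishes on $Z_\ell$ differs from a multiple of $\ell$ by an element of $N_\ell$. So we need an $\ell$ with $N_\ell=\{0\}$.

Suppose there is none. Locally in $\ell$, the space $N_\ell$ is defined by countably many linear equations that depend analytically on $\ell$, namely the vanishing of Taylor coefficients. Near a point where their rank is maximal, we can choose $0\neq f_\ell\in N_\ell$ analytically in $\ell$. The function $(\ell,x)\mapsto f_\ell(x)$ vanishes on the smooth hypersurface $\{\ell(x)=0\}$ of $V\times M$. Hence, locally,
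$$
f_\ell(x)=q(\ell,x)\,\ell(x)^j,
$$
where $j\geq1$ and $q$ is analytic and not identically zero on that hypersurface. Fix $\ell$ such that $q(\ell,\cdot)$ is a nonzero germ on $Z_\ell$. If $j=1$, then $q(\ell,e)=0$, because $d_ef_\ell=0$.

Among the $g\in V$ with $g|_{Z_\ell}\neq0$, choose one whose restriction vanishes at $e$ to the highest order $r\geq1$. Differentiate the last identity $j$ times with respect to $\ell$ in the direction $g$. This produces an element of $V$ whose restriction to $Z_\ell$ is $j!\,q(\ell,\cdot)\,g^j$. That restriction is nonzero and vanishes to order greater than $r$, which is a contradiction.

Repeating the argument $m-1$ times, we find a transversal $P\in\calP_e$ that is spanned by the germ of $M\cap P$. Write this curve as a graph over one local coordinate of $M$. Its Taylor coefficients are rational functions of the $m-1$ forms that define $P$, and some $k\times k$ minor of these coefficients is not identically zero. Thus almost every $P\in\calP_e$ is transversal and is spanned by the germ of $M\cap P$ at $e$.

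On an analytic curve that spans $P$, the Wronskian has only isolated zeros. Fubini's theorem for the submersion $\calF\to G(d,k)$ completes the proof.
\end{proof}

The next lemma is the version for $k$-planes of \cite[Proposition~1.3]{HJL}.

\begin{lemma}\label{lem:slice}
Let $\mu$ be a compactly supported probability measure with $\mu(B(x,r))\leq Cr^q$, where $q>d-1$. Let $e\in S^{d-1}$ and $0<s<q-(d-k)$. Then, for almost every $P\in\calP_e$, we have $\dimH(\spt\mu\cap(y+P))\geq s$ for a set of $y\in P^\perp$ of positive measure.
\end{lemma}

\begin{proof}
Put $j=d-k\leq d-2$, and let $\pi_V$ denote the orthogonal projection onto $V$. A cylinder of radius $r$ and length $R\geq r$ has $\mu$-measure $O(Rr^{q-1})$. Since $q-1>j$ and $q>s+j$, summation over dyadic $r\leq R$ gives
$$
E:=\iint|x-x'|^{-s}\,|\pi_{e^\perp}(x-x')|^{-j}\,d\mu(x)\,d\mu(x')<\infty.
$$
The space $P^\perp$ is a uniformly random $j$-dimensional subspace of $e^\perp$. So the event $|\pi_{P^\perp}v|\leq r$ has probability $O(r^j|\pi_{e^\perp}v|^{-j})$; see \cite[Chapter~3]{Mattila1995}.

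By Fatou's lemma, for almost every $P$ the measure $(\pi_{P^\perp})_\#\mu$ has finite lower density at almost all of its points. It is therefore absolutely continuous. For almost every $y$, the sliced measure $\mu_{P,y}$ exists as the weak limit of $r^{-j}\mu|_{\{|\pi_{P^\perp}x-y|\leq r\}}$ when $r\to0$; see \cite[Chapter~10]{Mattila1995}. It is supported in $\spt\mu\cap(y+P)$, and by absolute continuity it is nonzero for a set of $y$ of positive measure.

Lower semicontinuity, Fatou's lemma and the probability bound above give
$$
\int_{\calP_e}\int_{P^\perp}\iint|x-x'|^{-s}\,d\mu_{P,y}(x)\,d\mu_{P,y}(x')\,dy\,dP\lesssim E.
$$
Thus almost all sliced measures have finite $s$-energy, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $m=1$, then $M$ is non-degenerate outside a discrete set, and \eqref{eq:main} follows from Theorem~\ref{thm:curve}.

Let $m\geq2$. As observed in \cite{HJL}, if $e\in P$ then
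$$
\Vis_e(K)\cap(y+P)=\Vis_e\big(K\cap(y+P)\big).
$$
Fix $P$ and $y$, and apply Theorem~\ref{thm:curve} in the $k$-plane $y+P$. For almost every $e\in M\cap P$ such that $(e,P)$ is good, we get
\begin{equation}\label{eq:slicebound}
\dimH\big(\Vis_e(K)\cap(y+P)\big)\leq k-1/k.
\end{equation}
The triples $(e,P,y)$ for which \eqref{eq:slicebound} fails are those whose slice carries a Frostman measure of exponent greater than $k-1/k$. They form a projection of a Borel set, and hence a measurable set. By Lemma~\ref{lem:bertini} and Fubini's theorem, almost every $e\in M$ satisfies \eqref{eq:slicebound} for almost every $P\in\calP_e$ and almost every $y\in P^\perp$.

Take such an $e$, and suppose that $\dimH\Vis_e(K)>q>d-1/k$. Frostman's lemma provides a measure as in Lemma~\ref{lem:slice} with support in $\Vis_e(K)$. That lemma, with $k-1/k<s<q-(d-k)$, contradicts \eqref{eq:slicebound}. This proves \eqref{eq:main}.

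For sharpness, let $k=d-m+1$ and $\gamma(t)=(1,t,\dots,t^{k-1})$. Let $K_0\subset\R^k$ be the set given by Theorem~\ref{thm:curve}. Put
$$
M=\Big\{\frac{(\gamma(t),v)}{|(\gamma(t),v)|}:\ 0<t<1,\ v\in\R^{m-1}\Big\},\qquad K=K_0\times[0,1]^{m-1}.
$$
Then $M$ is a connected analytic manifold of dimension $m$ that spans $\R^d$. If $e\in M$ corresponds to $(t,v)$, then $\Vis_e(K)$ contains $\Vis_{\gamma(t)}(K_0)\times[0,1]^{m-1}$. This set has dimension at least $k-1/k+m-1=d-1/(d-m+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrend} F.~A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946).

\bibitem{BGHS} D.~Beltran, S.~Guo, J.~Hickman and A.~Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. \textbf{393} (2021).

\bibitem{BDG} J.~Bourgain, C.~Demeter and L.~Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016).

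\bibitem{Dabrowski} D.~D\k{a}browski, \emph{Visible parts and slices of Ahlfors regular sets}, Discrete Anal. (2024), arXiv:2305.16026.

\bibitem{FO} K.~F\"assler and T.~Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. Lond. Math. Soc. \textbf{109} (2014).

\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{GGW} S.~Gan, S.~Guo and H.~Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, arXiv:2211.09508.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988).

\bibitem{GLYZ} S.~Guo, Z.~K. Li, P.-L. Yung and P.~Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021).

\bibitem{GIOW} L.~Guth, A.~Iosevich, Y.~Ou and H.~Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020).

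\bibitem{HJL} Y.~He, C.~Jian and Y.~Liang, \emph{Visibility problem in higher dimensions}, arXiv:2609.35388.

\bibitem{HPVZ} Z.~Hunter, C.~Pohoata, J.~Verstraete and S.~Zhang, \emph{Large point-line matchings and small Nikodym sets}, arXiv:2601.19879.

\bibitem{JJMO} E.~J\"arvenp\"a\"a, M.~J\"arvenp\"a\"a, P.~MacManus and T.~C. O'Neil, \emph{Visible parts and dimensions}, Nonlinearity \textbf{16} (2003).

\bibitem{JeonOh} S.~Jeon and C.~Oh, \emph{Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.

\bibitem{KLO} H.~Ko, S.~Lee and S.~Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi \textbf{11} (2023).

\bibitem{LiTaylor} Z.~Li and K.~Taylor, \emph{Improved estimate for visible parts of planar Ahlfors-regular sets}, arXiv:2611.36647.

\bibitem{LZ} A.~Logunov and D.~Zakharov, \emph{A fractal-like configuration of point-line pairs for the minimal distance problem}, preprint, 2025.

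\bibitem{Mattila1995} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mattila2004} P.~Mattila, \emph{Hausdorff dimension, projections, and the Fourier transform}, Publ. Mat. \textbf{48} (2004).

\bibitem{ONeil} T.~C. O'Neil, \emph{The Hausdorff dimension of visible sets of planar continua}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Orponen2023} T.~Orponen, \emph{On the dimension of visible parts}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{Orponen2026} T.~Orponen, \emph{Planar sets with large visible parts}, arXiv:2606.29839.

\bibitem{OR} T.~Orponen and A.~Rutar, preprint, 2026, arXiv:2606.06965.

\bibitem{Pohoata} C.~Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422.

\bibitem{PS} M.~Pramanik and A.~Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007).

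\end{thebibliography}

\end{document}
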